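\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rH}{\mathrm H}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ra}{\rightarrow}

\title[Curve classes on Calabi--Yau manifolds]
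{Quotients of spheres and curve classes on Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the integral Hodge conjecture for one-cycles fails for
Calabi--Yau manifolds of every dimension at least four, using equivariant
degenerations of intersections of quadrics. On a very general member of a
twenty-dimensional family of fourfolds, every curve class is divisible by two.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $X$ be a smooth complex projective variety of dimension $n$, and
$$
\Alg(X)\subseteq \rH_2(X,\bZ)\simeq \rH^{2n-2}(X,\bZ)
$$
the subgroup generated by algebraic curves. The {\em integral Hodge conjecture
for one-cycles} asserts that $\Alg(X)$ contains all integral Hodge classes.
When $\rH^2(X,\cO_X)=0$, this means that $\Alg(X)=\rH_2(X,\bZ)$.
It is false in general, by Koll\'ar \cite{Trento}, but holds when
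\begin{itemize}
\item $n=3$ and $X$ is uniruled, or $K_X$ is trivial and $\rH^2(X,\cO_X)=0$
\cite{Voisin},
\item $n=3$ and $X$ has Kodaira dimension zero and $p_g=1$ \cite{Totaro},
\item $X$ is hyperk\"ahler of $K3^{[m]}$ or generalized Kummer type \cite{MO},
\item $n\ge 3$ and $X$ is an anticanonical hypersurface in a smooth toric Fano
variety \cite{Skauli},
\item $X$ is rationally connected, according to the recent preprint \cite{RC}.
\end{itemize}

We say that $X$ is {\em Calabi--Yau} if
$$
K_X\simeq \cO_X \quad\text{and}\quad \rH^i(X,\cO_X)=0, \quad 0<i<n.
$$
The status of the conjecture for varieties with trivial canonical class is
raised in the introductions to \cite{MO} and \cite{Perry}. Our focus is whether
the theorems of Voisin and Totaro on Calabi--Yau threefolds, and on threefolds
of Kodaira dimension zero, persist in higher dimensions.

Let $S$ and $S'$ be K3 surfaces with Enriques involutions $e$ and $e'$. The
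quotient
\begin{equation}
\label{eqn:four}
X=(S\times S')/\langle (e,e')\rangle
\end{equation}
is a Calabi--Yau fourfold with fundamental group $\bZ/2$.

\begin{theo}
\label{theo:main}
Suppose that the pair of Enriques surfaces $(S/e,S'/e')$ is very general. Then
$$
\rH_2(X,\bZ)\simeq \bZ^{20}\oplus(\bZ/2)^3
\quad\text{and}\quad
\Alg(X)=2\,\rH_2(X,\bZ).
$$
In particular, the group of integral Hodge classes of degree six modulo
algebraic classes is $(\bZ/2)^{23}$.
\end{theo}

Thus every line bundle on $X$ has even degree on every curve.

\begin{theo}
\label{theo:all}
For each $n\ge 4$, the integral Hodge conjecture for one-cycles fails for
\begin{enumerate}
\item a Calabi--Yau manifold of dimension $n$;
\item a simply connected smooth projective $n$-fold $Z$ of Kodaira dimension
zero, with $p_g=1$ and $\rH^i(Z,\cO_Z)=0$ for $0<i<n$.
\end{enumerate}
Both may be chosen to be defined over $\bQ$.
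\end{theo}

The bound on $n$ is sharp in both parts, by \cite{Voisin,Totaro}.
We do not settle the case of manifolds that are simultaneously simply connected
and Calabi--Yau; see Section~\ref{sect:questions}.

The closest earlier results are due to Benoist and Ottem \cite{BO}, for the
product of an Enriques surface and a very general elliptic curve, and to
Engel, de Gaay Fortman, and Schreieder \cite{EGS}, for very general principally
polarized abelian varieties of dimension at least four. In the first case
$K_X$ is nontrivial, in the second $\rH^2(X,\cO_X)\neq 0$, and in both
$b_1(X)>0$. Specialization of curves goes back to \cite{Trento}; the
nonalgebraic homology of a reducible fiber is exploited by Ottem and Suzuki
\cite{OS}. Reduction modulo $p$ as a source of examples over $\bQ$ is an idea
of Hassett and Tschinkel, recorded in \cite[Rem.~5.9]{CTV} and developed in
\cite{TotaroQ}.

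\medskip

We work with quotients $X=V/G$ of varieties $V$ admitting a $G$-equivariant
continuous map to a product of spheres $\Sigma$. The induced map
$X\ra \Sigma/G$ is surjective on homology but kills the classes of curves.
Section~\ref{sect:gen} collects background on specialization and on Enriques
surfaces. We construct the families, and the maps to spheres, in
Section~\ref{sect:families}. Section~\ref{sect:quotients} contains the proofs
of the theorems: for Theorem~\ref{theo:main}, a single obstruction is moved by
reflections until it detects all of homology modulo two. Open questions appear
at the end.

\section{Generalities}
\label{sect:gen}

\subsection{Specialization of curves}

We use the following standard principle.

\begin{lemm}
\label{lemm:spec}
Let $T$ be a connected complex manifold and $\cX\subset \bP^N\times T$ a closed
analytic subspace, with fibers $X_t$. Then for $t$ outside a countable union of
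proper closed analytic subsets of $T$, and for all $t_0\in T$, every curve in
$X_t$ is homologous in $\cX$ to an algebraic one-cycle in $X_{t_0}$.
\end{lemm}

\begin{proof}
The relative Hilbert scheme has countably many irreducible components, each
proper over $T$. Remove the images of those that do not surject onto $T$.
A curve in one of the remaining fibers lies in a flat family, over a connected
base, that has a member in $X_{t_0}$. The cycles associated with the members of
this family are homologous in $\cX$.
\end{proof}

\subsection{Enriques involutions}
\label{sect:enriques}

Our reference is \cite[Ch.~VIII, \S\S 11, 19--21]{BHPV}.
Let $U$ be the hyperbolic plane, $M=U\oplus E_8(-1)$, and
$$
L=U\oplus M\oplus M,\quad \rho(z,a,b)=(-z,b,a).
$$
The eigenlattices of $\rho$ are
$$
L^+\simeq M(2), \quad L^-\simeq U\oplus M(2).
$$
Every K3 surface $S$ with an Enriques involution $e$ admits a {\em marking},
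i.e., an isometry $\rH^2(S,\bZ)\simeq L$ carrying $e^*$ to $\rho$. We identify
$\rH_2(S,\bZ)$ with $\rH^2(S,\bZ)$ via Poincar\'e duality. The coinvariants are
\begin{equation}
\label{eqn:coinv}
L_\rho:=L/(1-\rho)L\simeq U/2U\oplus M,
\end{equation}
and the intersection form identifies
$$
\Lambda:=L^-/2L^-=(L/2L)^\rho \quad\text{with}\quad \Hom(L_\rho,\bZ/2),
$$
a vector space of dimension $12$ over $\bF_2$.

The domain
$$
\{[\omega]\in \bP(L^-\otimes \bC)\,|\, \omega^2=0,\ \omega\cdot\bar\omega>0\}
$$
has two components, exchanged by the isometry $(z,a,b)\mapsto(-z,a,b)$. Fix one
of them, and let $\cD$ be the complement in it of the locally finite union of
hyperplanes $\delta^\perp$, where $\delta\in L^-$ and $\delta^2=-2$. This is a
connected manifold. We only use markings with periods in the chosen component,
and recall:
\begin{itemize}
\item The periods of marked pairs $(S,e)$ are precisely the points of $\cD$.
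The period map identifies the Kuranishi space of $S/e$ with an open subset of
$\cD$. In particular, all Enriques surfaces are deformation equivalent.
\item Two marked pairs with the same period, and with Picard lattice $L^+$, are
isomorphic, compatibly with the markings up to sign.
\end{itemize}
The second statement is the Torelli theorem for K3 surfaces: since $L^+$ has no
$(-2)$-classes, the ample cone is the positive cone.

For $\delta\in L^-$ with $\delta^2=-2$, the reflection
$$
s_\delta(x)=x+(x\cdot\delta)\delta
$$
is an isometry of $L$ commuting with $\rho$. It has fixed points in each
component of the period domain, and so preserves $\cD$.

\section{Degenerating families}
\label{sect:families}

\subsection{Construction}
\label{sect:construct}

For $m\ge 1$, consider the family $\cV^m$ of intersections of quadrics
$V^m_t\subset\bP^{2m+1}$ given by
\begin{equation}
\label{eqn:quadrics}
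x_i^2=Q_i(y):=y_i^2+t\sum_{j=0}^m \frac{y_j^2}{i+j+1}, \quad i=0,\ldots,m.
\end{equation}
The group $W_m=\{\pm1\}^{m+1}$ acts on it by changing the signs of the $y_i$.
It acts in the same way on the unit sphere $\bS^m\subset \bR^{m+1}$.

Fix $m_1,\ldots,m_r\ge 1$, and let $d=(2\max_a m_a+1)!$.

\begin{lemm}
\label{lemm:smooth}
There is an open subscheme $B\subset \Spec(\bZ[1/d][t])$, containing $\{t=0\}$,
such that for $m\in\{m_1,\ldots,m_r\}$:
\begin{enumerate}
\item $\cV^m$ is smooth, of relative dimension $m$, over
$B^\circ:=B\setminus\{t=0\}$;
\item at each point of $\cV^m$ over $B$, both vectors $x$ and $y$ are nonzero.
\end{enumerate}
\end{lemm}

\begin{proof}
The coefficient matrix of the $Q_i$ is $A=1+th$, where $h_{ij}=1/(i+j+1)$. By
Cauchy's determinant formula, all minors of $h$ are units in $\bZ[1/d]$. The
minor of $A$ with rows $I$ and columns $J$ has the form
$$
t^{|I\setminus J|}\,u_{IJ}(t), \quad
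u_{IJ}(0)=\pm\det(h_{I\setminus J,\,J\setminus I}).
$$
Define $B$ by inverting the $u_{IJ}$. Then $A$ is invertible over $B$, which
gives (2). Over $B^\circ$, any $m+1$ columns of the matrix $(1\,|\,{-A})$ are
independent. Hence at least $m+2$ coordinates are nonzero at each point of
$\cV^m$, and the Jacobian matrix has rank $m+1$.
\end{proof}

The smooth complex fibers $V^m_t$ have trivial canonical class, satisfy
$\rH^i(\cO)=0$ for $0<i<m$, and are simply connected if $m\ge 2$. By the residue
formula, $w\in W_m$ acts on the volume form, and on $\rH^m(\cO)$, via
$\prod_i w_i$. The element $-1\in W_m$ acts freely, by
Lemma~\ref{lemm:smooth}(2). For $m=2$ it is an Enriques involution.

Now let $G$ be a subgroup of $\prod_a W_{m_a}$, and put
$$
\cV=\cV^{m_1}\times_B\cdots\times_B\cV^{m_r},\quad
\Sigma=\bS^{m_1}\times\cdots\times \bS^{m_r},\quad
\cX=\cV/G.
$$
Since $|G|$ is invertible on $B$, the fibers of $\cX$ are $X_t=V_t/G$.

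The fiber $V^m_0$ is the union of the linear subspaces
$$
\{x_i=\epsilon_iy_i,\ i=0,\ldots,m\},\quad \epsilon\in\{\pm1\}^{m+1}.
$$
Write $P_\epsilon\subset V_0$ for the products of such subspaces. Projection to
the $x$-coordinates is $G$-invariant and gives a morphism
$$
X_0\ra P:=\bP^{m_1}\times\cdots\times\bP^{m_r}.
$$
Each $P_\epsilon$ maps isomorphically to $P$, and thus embeds in $X_0$ as a
section. These sections cover $X_0$.

\subsection{Curves and spheres}

\begin{prop}
\label{prop:sphere}
There is a disc $\Delta\subset B(\bC)$ centered at $0$ and a continuous map
$$
\Phi:\cX_\Delta\ra \Sigma/G
$$
whose restrictions $\Phi_t$ to the fibers satisfy:
\begin{enumerate}
\item $\Phi_0$ is null-homotopic on each $P_\epsilon\subset X_0$;
\item for real $t>0$, the map $\Phi_t$ has a right inverse up to homotopy.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to work $W_m$-equivariantly with a single factor $\cV^m$. The vector
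$$
\big(\operatorname{Re}(x_0\bar y_0),\ldots,
\operatorname{Re}(x_m\bar y_m)\big)\in\bR^{m+1}
$$
is well defined on $\bP^{2m+1}(\bC)$ up to positive scalars. On the subspace
$\{x_i=\epsilon_iy_i\}$ it equals $(\epsilon_i|y_i|^2)_i$, which is nonzero. By
compactness, it is nonzero on $V^m_t$ for small $t$. Normalizing, we obtain an
equivariant map
$$
\phi:\cV^m_\Delta\ra\bS^m.
$$
It sends $\{x_i=\epsilon_iy_i\}$ into a closed orthant of the sphere, which is
contractible. This gives (1).

For $t>0$ the forms $Q_i$ are positive definite, so that
$$
\sigma:\bS^m\ra V^m_t,\quad
y\mapsto \big[\sqrt{Q_0(y)}:\cdots:\sqrt{Q_m(y)}:y_0:\cdots:y_m\big],
$$
is continuous and equivariant. The composition $\phi\circ\sigma$ multiplies each
coordinate by a positive $W_m$-invariant function. Linear interpolation,
followed by normalization, is an equivariant homotopy from $\phi\circ\sigma$ to
the identity. This gives (2).
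\end{proof}

\begin{coro}
\label{coro:curves}
For $t\in\Delta$ outside a countable set, the class of every curve in $X_t$ lies
in the kernel of
$$
\Phi_{t*}:\rH_2(X_t,\bZ)\ra \rH_2(\Sigma/G,\bZ).
$$
For all real $t>0$ in $\Delta$, this homomorphism is surjective.
\end{coro}

\begin{proof}
Every irreducible curve in $X_0$ is contained in some $P_\epsilon$. Combine
Lemma~\ref{lemm:spec} with Proposition~\ref{prop:sphere}.
\end{proof}

\subsection{Specialization to finite characteristic}

The same obstruction applies when $t$ is $p$-adically small.

\begin{prop}
\label{prop:arith}
Let $\cZ\ra B^\circ$ be smooth and projective, and $f:\cZ\ra\cX$ a morphism over
$B$. Suppose there is a class $w\in\rH^2(\Sigma/G,\bZ/2)$ such that
$f^*\Phi_t^*w$ is nonzero on $\rH_2(Z_t,\bZ)$ for all small $t>0$. Then, for
every prime $p\nmid d$, the fiber $Z_p$ over $t=p$ is defined over $\bQ$ and
satisfies
$$
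\Alg(Z_p)\neq \rH_2(Z_p(\bC),\bZ).
$$
\end{prop}

\begin{proof}
Let $R$ be the strict henselization of $B$ at the closed point $(p,t)$. Then
$R_0=R/(t)$ is a strict henselization of $\bZ_{(p)}$, which we embed in $\bC$.

We first extend $\Phi_0^*w$ to a class over $R$. Over each torus orbit in $P$,
any two of the sections $P_\epsilon\subset X_0$ either coincide or are disjoint.
Thus $X_0$ is stratified, over $\bZ[1/d]$, by split tori. By excision, the
higher direct images of $\bZ/2$ under $X_0\ra\Spec(\bZ[1/d])$ are locally
constant. Together with proper base change, this gives isomorphisms
$$
\rH^2(\cX_R,\bZ/2)\simeq \rH^2(X_{0,R_0},\bZ/2)\simeq \rH^2(X_0(\bC),\bZ/2).
$$
Let $\alpha\in \rH^2(\cX_R,\bZ/2)$ correspond to $\Phi_0^*w$. It vanishes on each
$P_\epsilon$ over $\bC$, hence also over $\bar\bF_p$, by smooth and proper base
change. Therefore, $\alpha$ has degree zero on every curve in
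$X_{0,\bar\bF_p}$.

Consider the local homomorphism $R\ra R_0$ with $t\mapsto p$. A curve in $X_p$
defined over $\bar\bQ$ extends to a flat proper family over a discrete valuation
ring finite over $R_0$, with closed fiber in $X_{0,\bar\bF_p}$. The degree of
$\alpha$ is constant in this family, as the trace map for flat curves commutes
with base change \cite[Exp.~XVIII, \S 1.1]{SGA4}. So $\alpha$ has degree zero on
this curve. Every complex curve in $Z_p$ is algebraically equivalent to one
defined over $\bar\bQ$, whence $f^*\alpha$ vanishes on $\Alg(Z_p)$.

It remains to see that $f^*\alpha$ is nonzero on $\rH_2(Z_p(\bC),\bZ)$. For a
smooth complex projective variety $Z$, we have
$$
\Hom(\rH_2(Z,\bZ),\bQ_2/\bZ_2)=\varinjlim_k \rH^2(Z,\bZ/2^k).
$$
Thus a class in $\rH^2(Z,\bZ/2)$ is nonzero on $\rH_2(Z,\bZ)$ if and only if its
image in $\rH^2(Z,\bZ/2^k)$ is nonzero for every $k$.

The class $\alpha$ is defined over a connected \'etale neighborhood $B'\ra B$ of
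$(p,t)$. This scheme is regular, so its open subset $B'^\circ$ over $B^\circ$ is
connected. The images of $f^*\alpha$ give sections of locally constant sheaves
on $B'^\circ$, with stalks $\rH^2(Z_t,\bZ/2^k)$. The point
$R\ra R_0\subset\bC$ over $t=0$ determines a lift of a small disc $\Delta$ to
$B'(\bC)$. The classes $\alpha$ and $\Phi^*w$ agree on $X_0(\bC)$, hence on
$\cX_\Delta$ after shrinking $\Delta$. By assumption, our sections are nonzero
at small $t>0$. They are therefore nonzero at every geometric point of
$B'^\circ$, including the one over $t=p$.
\end{proof}

\section{Analysis of quotients}
\label{sect:quotients}

\subsection{The fourfold}
\label{sect:four}

Take $m_1=m_2=2$ and $G=\langle(-1,-1)\rangle$. Then $X_t$ has the form
\eqref{eqn:four}, with $S=S'=V^2_t$. Fix a small $t>0$ outside the countable set
of Corollary~\ref{coro:curves}, and a marking of $S$. Define
$$
v=\phi^*[\bS^2]^\vee\in\rH^2(S,\bZ),\quad
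k=\sigma_*[\bS^2]\in \rH_2(S,\bZ),
$$
where $[\bS^2]^\vee$ is the orientation class. The antipodal map of $\bS^2$ has
degree $-1$, so that
\begin{equation}
\label{eqn:vk}
v,k\in L^-,\quad v^2=0,\quad v\cdot k=1.
\end{equation}

\begin{lemm}
\label{lemm:homology}
Let $X$ be any fourfold of the form \eqref{eqn:four}. Then
$$
\rH_2(X,\bZ)\simeq \bZ^{20}\oplus(\bZ/2)^3
$$
is a quotient of $L_\rho\oplus L_\rho$, and $2\,\rH_2(X,\bZ)\subseteq\Alg(X)$.
\end{lemm}

\begin{proof}
Let $\pi:S\times S'\ra X$ be the universal cover. Since $\rH_2(G,\bZ)=0$, the
Cartan--Leray spectral sequence gives an exact sequence
$$
\bZ/2=\rH_3(G,\bZ)\ra L_\rho\oplus L_\rho
\stackrel{\pi_*}{\longrightarrow}\rH_2(X,\bZ)\ra 0.
$$
All such fourfolds are deformation equivalent, so we may compute the group for
$X=X_t$. The map $(\sigma,\sigma):\bS^2\ra S\times S$ represents $(k,k)$. Its
composition with $\pi$ factors through $\bR\bP^2$, thus $\pi_*(k,k)=0$. By
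\eqref{eqn:vk}, the image of $(k,k)$ in $L_\rho\oplus L_\rho$ is $2$-torsion,
and it is nonzero, being detected by $(v,0)\in\Lambda\oplus\Lambda$. Hence it
generates the kernel, and \eqref{eqn:coinv} yields the group structure.

For $\gamma\in L\oplus L$ we have $2\pi_*\gamma=\pi_*(\gamma+\rho\gamma)$. The
class $\gamma+\rho\gamma$ lies in $L^+\oplus L^+$, so it is algebraic by the
Lefschetz theorem on $(1,1)$-classes for $S$ and $S'$.
\end{proof}

Given markings of $S$ and $S'$, we may thus regard $\Hom(\rH_2(X,\bZ),\bZ/2)$ as
a subspace of $\Lambda\oplus\Lambda$, of dimension $23$. Let
$$
\Ann(X)\subseteq \Hom(\rH_2(X,\bZ),\bZ/2)\subset \Lambda\oplus\Lambda
$$
be the subspace of functionals vanishing on $\Alg(X)$.

\begin{lemm}
\label{lemm:first}
We have $(v,v)\in\Ann(X_t)$.
\end{lemm}

\begin{proof}
The quotient $\Sigma/G=(\bS^2\times\bS^2)/\pm1$ is a closed four-manifold, in
which the image of the diagonal is an embedded $\bR\bP^2$. Let
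$w\in \rH^2(\Sigma/G,\bZ/2)$ be its Poincar\'e dual. The pullback of $w$ to
$\Sigma$ is dual to the diagonal, hence is the sum of the orientation classes of
the factors. Therefore
$$
\pi^*\Phi_t^*w=(v,v) \pmod 2,
$$
and Corollary~\ref{coro:curves} applies.
\end{proof}

\subsection{Reflections}
\label{sect:reflect}

We now let the two surfaces vary independently.

\begin{prop}
\label{prop:generic}
There is a subspace $\Ann\subseteq\Lambda\oplus\Lambda$ such that
\begin{enumerate}
\item $\Ann(X)=\Ann$ when the periods of $S$ and $S'$ form a very general point
of $\cD\times\cD$;
\item $\Ann(X)\subseteq \Ann$ for all $X$;
\item $\Ann$ is stable under $(s_\delta,1)$ and $(1,s_\delta)$, for all
$\delta\in L^-$ with $\delta^2=-2$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $X$, with markings, and let $T$ be a small polydisc in the product of the
Kuranishi spaces of $S/e$ and $S'/e'$. The resulting family of fourfolds is
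topologically trivial. It is projective, since line bundles on Enriques surfaces
extend to small deformations. By Lemma~\ref{lemm:spec},
$$
\Ann(X_{\tau_0})\subseteq \Ann(X_\tau)
$$
for very general $\tau\in T$ and all $\tau_0\in T$. In particular,
$\Ann(X_\tau)$ takes the same value $\Ann_T$ at all very general $\tau$, and
$\Ann(X)\subseteq\Ann_T$.

The polydiscs $T$ form an open covering of $\cD\times\cD$. At a very general
point of an overlap, both Picard lattices equal $L^+$. There the periods
determine the marked pairs up to sign, and thus determine the subspace
$\Ann(X_\tau)$. Hence overlapping polydiscs have the same $\Ann_T$. As
$\cD\times\cD$ is connected, we obtain (1) and (2). For (3), compose one of the
markings of a very general $X$ with $s_\delta$. The new periods are again very
general in $\cD\times\cD$, and $X$ is unchanged.
\end{proof}

By Lemma~\ref{lemm:first}, $(v,v)\in\Ann$. Write
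$$
v=(a,b,r)\in U\oplus M(2),\quad v^2=2ab+r^2.
$$
On $M(2)$, all intersection numbers are even and all squares are divisible by
four. Now $v^2=0$ shows that $ab$ is even, while $v\cdot k=1$ shows that $a$ and
$b$ are not both even. Thus $a+b$ is odd.

For each $r'\in M(2)$, the vector
$$
\delta=\big(1,\,-1-\tfrac12 r'^2,\,r'\big)\in L^-
$$
satisfies
$$
\delta^2=-2,\quad \delta\equiv(1,1,r') \pmod 2,\quad
v\cdot\delta\equiv a+b\equiv 1 \pmod 2.
$$
Hence $s_\delta(v)\equiv v+\delta$, and Proposition~\ref{prop:generic}(3) gives
$$
(\delta,0),\ (0,\delta)\in\Ann.
$$
These vectors $\delta$ span the subspace
$$
\Lambda_0=\{(c,c,r')\}\subset\Lambda,
$$
which has dimension $11$ and does not contain $v$. So $\Ann$ contains
$\Lambda_0\oplus\Lambda_0$ as well as $(v,v)$, and has dimension at least $23$.

For very general $X$, it follows that {\em every} homomorphism
$\rH_2(X,\bZ)\ra\bZ/2$ vanishes on $\Alg(X)$, i.e.,
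$\Alg(X)\subseteq 2\,\rH_2(X,\bZ)$. In view of Lemma~\ref{lemm:homology},
Theorem~\ref{theo:main} is proved.

\subsection{Free actions}
\label{sect:free}

We prove Theorem~\ref{theo:all}(1). When $G$ acts freely, we may take
$\cZ=\cX_{B^\circ}$ in Proposition~\ref{prop:arith}. By the surjectivity in
Corollary~\ref{coro:curves}, it suffices to find such a $G$ with Calabi--Yau
quotient, and a class $w$ that is nonzero on $\rH_2(\Sigma/G,\bZ)$.

For $n=4$, we use the data of Section~\ref{sect:four}. The class $w$ from
Lemma~\ref{lemm:first} is nonzero on the image of $\bS^2\times\{\mathrm{pt}\}$.

\begin{exam}
Let $S\subset\bP^5$ be the K3 surface
$$
x_i^2=y_i^2+7\Big(\frac{y_0^2}{i+1}+\frac{y_1^2}{i+2}+\frac{y_2^2}{i+3}\Big),
\quad i=0,1,2,
$$
with involution $e(x,y)=(x,-y)$. The homology of the Calabi--Yau fourfold
$(S\times S)/\langle(e,e)\rangle$ in degree two is not generated by curves.
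\end{exam}

For $n\ge5$, take
$$
(m_1,m_2,m_3)=(2,2,n-4),\quad
G=\langle(-1,1,\iota),\,(1,-1,\iota)\rangle,
$$
where $\iota$ changes the sign of $y_0$ only. The action is free, as it is
already free on the product of the first two factors. The top-degree classes in
$\rH^*(\cO)$ of the three factors transform via the three nontrivial characters
of $G\simeq(\bZ/2)^2$. The only nontrivial invariant product of these is the
product of all three. Hence $X_t$ is Calabi--Yau.

A fixed point of $\iota$ in $\bS^{n-4}$ gives a section of
$$
\Sigma/G\ra \bR\bP^2\times\bR\bP^2.
$$
Let $w$ be the pullback of the cup product of the generators of
$\rH^1(\bR\bP^2,\bZ/2)$ on the two factors. It is nonzero on the torus
$\bR\bP^1\times\bR\bP^1$ in this section, as required.

This last obstruction is pulled back from a product of Enriques surfaces, and is
of the type considered in \cite{BO}. It vanishes on the homology of the fourfold
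\eqref{eqn:four}, where the two double covers become equal.

\subsection{Actions with fixed points}
\label{sect:fixed}

We turn to Theorem~\ref{theo:all}(2). Take $r=1$ and $m_1=n$, and choose $G$ as
follows:
\begin{itemize}
\item $n$ even: $G\simeq\bZ/2$ changes the signs of $y_1,\ldots,y_n$.
\item $n$ odd: partition $\{0,\ldots,n\}$ into blocks of sizes $2$, $2$, and
$n-3$. Each nontrivial element of $G\simeq(\bZ/2)^2$ changes the signs of the
coordinates in two of the blocks.
\end{itemize}
In both cases, a nontrivial $g\in G$ changes the signs of the $y_j$, $j\in J$,
where $|J|$ is even and $4\le |J|\le n$. Thus $G$ preserves the volume form. By
Lemma~\ref{lemm:smooth}(2), the fixed locus of $g$ on $V_t$ is
$$
V_t\cap\{y_j=0,\ j\in J\},
$$
and the fixed loci of distinct nontrivial elements are disjoint. Each is
nonempty of codimension $|J|$, and smooth over $B^\circ$, since $2$ is
invertible.

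Blow up these loci and divide by $G$. Each nontrivial element now fixes exactly
its own exceptional divisor, so we obtain a smooth projective family
$\cZ\ra B^\circ$ with a morphism $f:\cZ\ra\cX$. Its complex fibers have the
following properties:
\begin{itemize}
\item $Z_t$ is simply connected, as the quotient of a simply connected manifold
by a group generated by elements with fixed points \cite{Armstrong};
\item $\rH^i(Z_t,\cO)=\rH^i(V_t,\cO)^G$ is one-dimensional for $i=0,n$ and zero
otherwise;
\item $K_{Z_t}$ is an effective $f$-exceptional divisor, with coefficients
$|J|/2-1$, so the Kodaira dimension is zero.
\end{itemize}

\begin{lemm}
\label{lemm:borel}
We have $\rH^2(\bS^n/G,\bZ/2)\neq0$.
\end{lemm}

\begin{proof}
Let $q:\bS^n\times_G EG\ra\bS^n/G$ be the projection from the Borel
construction. Since $\bS^n$ is simply connected, the Leray spectral sequence
gives an exact sequence
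$$
\Hom(G,\bZ/2)\ra \rH^0(\bS^n/G,R^1q_*\bZ/2)\ra \rH^2(\bS^n/G,\bZ/2).
$$
The stalks of $R^1q_*\bZ/2$ are the duals of the stabilizers. So this sheaf is
$\bZ/2$ along the image of the fixed loci, and zero elsewhere. For $n$ even,
that image consists of two points, while $\Hom(G,\bZ/2)$ has dimension one. For
$n$ odd, it has three components, while $\Hom(G,\bZ/2)$ has dimension two. In
either case, the first arrow is not surjective.
\end{proof}

Choose $0\neq w\in\rH^2(\bS^n/G,\bZ/2)$. For small $t>0$ we have
$\Phi_t^*w\neq0$, by Proposition~\ref{prop:sphere}(2). The fibers of
$f:Z_t\ra X_t$ are points or projective spaces, so $R^1f_*\bZ/2=0$ and $f^*$ is
injective on $\rH^2(X_t,\bZ/2)$. As $Z_t$ is simply connected, the nonzero class
$f^*\Phi_t^*w$ is nonzero on $\rH_2(Z_t,\bZ)$. Proposition~\ref{prop:arith} now
gives the variety required in Theorem~\ref{theo:all}(2).

\subsection{Relations to large complex structure limits}
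\label{sect:questions}

Our construction shows why dimension three is special. If $\dim(\Sigma)=3$ and
$G$ preserves the orientation, then $\Sigma/G$ is a closed oriented
three-manifold. Thus $\rH_2(\Sigma/G,\bZ)\simeq\rH^1(\Sigma/G,\bZ)$, which
vanishes when $b_1(X_t)=0$. Torsion in $\rH_2(\Sigma/G,\bZ)$ first becomes
possible in dimension four.

The manifolds of Section~\ref{sect:free} are not simply connected, and those of
Section~\ref{sect:fixed} are resolutions of terminal singularities, with
nontrivial canonical class. We are left with:

\begin{quote}
Does the integral Hodge conjecture for one-cycles hold for all simply connected
Calabi--Yau manifolds?
\end{quote}

The space $\Sigma/G$ plays the role of the base of a torus fibration near a large
complex structure limit. For simply connected Calabi--Yau manifolds, Kontsevich
and Soibelman \cite{KS} predict that this base is a sphere. A counterexample in
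that setting would then require a different obstruction. It would also be
interesting to know whether $\rH_2(X,\bZ)/\Alg(X)$ can have odd torsion for a
Calabi--Yau fourfold $X$.

\begin{thebibliography}{BHPV04}

\bibitem[Arm68]{Armstrong}
M.~A. Armstrong.
\newblock The fundamental group of the orbit space of a discontinuous group.
\newblock {\em Proc. Cambridge Philos. Soc.}, 64:299--301, 1968.

\bibitem[BHPV04]{BHPV}
W.~Barth, K.~Hulek, C.~Peters, and A.~Van de Ven.
\newblock {\em Compact complex surfaces}.
\newblock Springer-Verlag, Berlin, second edition, 2004.

\bibitem[BO20]{BO}
O.~Benoist and J.~C. Ottem.
\newblock Failure of the integral Hodge conjecture for threefolds of Kodaira
dimension zero.
\newblock {\em Comment. Math. Helv.}, 95:27--35, 2020.

\bibitem[CTV12]{CTV}
J.-L. Colliot-Th\'el\`ene and C.~Voisin.
\newblock Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere.
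\newblock {\em Duke Math. J.}, 161:735--801, 2012.

\bibitem[EGS25]{EGS}
P.~Engel, O.~de Gaay Fortman, and S.~Schreieder.
\newblock Matroids and the integral Hodge conjecture for abelian varieties, 2025.
\newblock {\tt arXiv:2507.15704}.

\bibitem[Kol92]{Trento}
J.~Koll\'ar.
\newblock Trento examples.
\newblock In {\em Classification of irregular varieties}, volume 1515 of
{\em Lecture Notes in Math.} Springer-Verlag, Berlin, 1992.

\bibitem[KS06]{KS}
M.~Kontsevich and Y.~Soibelman.
\newblock Affine structures and non-Archimedean analytic spaces.
\newblock In {\em The unity of mathematics}, volume 244 of {\em Progr. Math.},
pages 321--385. Birkh\"auser, Boston, 2006.

\bibitem[MO18]{MO}
G.~Mongardi and J.~C. Ottem.
\newblock Curve classes on irreducible holomorphic symplectic varieties, 2018.
\newblock {\tt arXiv:1805.12019}.

\bibitem[OS19]{OS}
J.~C. Ottem and F.~Suzuki.
\newblock A pencil of Enriques surfaces with non-algebraic integral Hodge
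classes, 2019.
\newblock {\tt arXiv:1906.08994}.

\bibitem[Per20]{Perry}
A.~Perry.
\newblock The integral Hodge conjecture for two-dimensional Calabi--Yau
categories, 2020.
\newblock {\tt arXiv:2004.03163}.

\bibitem[RC26]{RC}
\newblock The integral Hodge conjecture for one-cycles on rationally connected
varieties, 2026.
\newblock {\tt arXiv:2612.11775}.

\bibitem[SGA4]{SGA4}
M.~Artin, A.~Grothendieck, and J.-L. Verdier.
\newblock {\em Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome 3},
volume 305 of {\em Lecture Notes in Math.}
\newblock Springer-Verlag, Berlin, 1973.

\bibitem[Ska19]{Skauli}
B.~Skauli.
\newblock Curve classes on Calabi--Yau complete intersections in toric
varieties, 2019.
\newblock {\tt arXiv:1911.03146}.

\bibitem[Tot13]{TotaroQ}
B.~Totaro.
\newblock On the integral Hodge and Tate conjectures over a number field.
\newblock {\em Forum Math. Sigma}, 1:e4, 2013.

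\bibitem[Tot19]{Totaro}
B.~Totaro.
\newblock The integral Hodge conjecture for 3-folds of Kodaira dimension zero,
2019.
\newblock {\tt arXiv:1907.08670}.

\bibitem[Voi06]{Voisin}
C.~Voisin.
\newblock On integral Hodge classes on uniruled or Calabi--Yau threefolds.
\newblock In {\em Moduli spaces and arithmetic geometry}, volume~45 of
{\em Adv. Stud. Pure Math.}, pages 43--73. Math. Soc. Japan, Tokyo, 2006.

\end{thebibliography}

\end{document}
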